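\documentclass[twoside,10pt]{amsart}

\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\newtheorem*{thm*}{Theorem}
\newtheorem*{quest*}{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\E{\mathcal{E}}
\def\ind{\mathrm{ind}}
\def\Deg{\mathrm{Deg}}
\def\End{\mathrm{End}}
\def\pr{\mathrm{pr}}
\def\spec#1{\mathrm{Spec}(#1)}

\begin{document}

\title{A degree map on families of unimodular rows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A family of polynomial maps $\C^n\to\C^n$ vanishing only at the origin has a degree in stable cohomotopy. We prove that, up to adding an integer, every stable cohomotopy class is such a degree. In particular, the $j$-th stable homotopy group of spheres splits off the $j$-th homotopy group of the space of these maps when $1\leq j\leq 2n-4$ and the multiplicity is large. The same construction shows that Nori's question on unimodular rows, even in the strong form due to Fasel, has a negative answer over smooth complex algebras for every $n\geq 3$, however divisible the multiplicity is.
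\end{abstract}

\maketitle

\section*{Introduction}

A row $(a_1,\ldots,a_n)$ over a commutative ring is unimodular if its entries generate the unit ideal, and completable if it is the first row of a matrix of determinant $1$. The second property means that the stably free module defined by the row is free. Very few operations are known to turn every unimodular row into a completable one. The basic example is due to Suslin (\cite[Theorem 2]{Su}).

\begin{thm*}[Suslin]
If $(a_1,\ldots,a_n)$ is unimodular and $m_1,\ldots,m_n$ are positive integers whose product is divisible by $(n-1)!$, then $(a_1^{m_1},\ldots,a_n^{m_n})$ is completable.
\end{thm*}

Nori asked whether the monomials $x_i^{m_i}$ can be replaced by any polynomials $f_1,\ldots,f_n$ over a field $k$ whose only common zero is the origin, provided $(n-1)!$ divides the length of $k[x_1,\ldots,x_n]/(f_1,\ldots,f_n)$. The case of forms over an algebraically closed field was settled by Mohan Kumar \cite{MK}. Fasel \cite{Fa} found a second obstruction for $n$ odd, a degree $\deg(f)$ in the Witt group $W(k)$, and strengthened the question by requiring it to vanish. Asok and Fasel \cite{AF} then proved that, in characteristic different from $2$, the length and the degree are the only obstructions.

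Suslin's theorem needs no ground field, and the two invariants still make sense when the coefficients of the $f_i$ lie in a smooth algebra. One is thus led to ask whether they account for the phenomenon in general.

\begin{quest*}
Let $R$ be a smooth $\C$-algebra and let $f_1,\ldots,f_n\in R[x_1,\ldots,x_n]$ generate an ideal with radical $(x_1,\ldots,x_n)$. Suppose that the length of $f$ is sufficiently divisible and that $\deg(f)=0$ in $W(R)$. Is $f(a)$ completable for every unimodular row $a$ over an $R$-algebra?
\end{quest*}

We show that the answer is no for every $n\geq 3$ (Theorem \ref{counter} in the text). Write $A_q=\C[x_1,\ldots,x_q,y_1,\ldots,y_q]/(\sum x_iy_i-1)$.

\begin{thm*}
Let $n\geq 3$, let $p$ be a prime dividing $n-1$ and let $q=\max(2,p-1)$. For every large enough multiple $\ell$ of $(n-1)!$, there is an $f$ as above over $R=A_q$, of length $\ell$ and with $\deg(f)=0$, such that $f(a)$ is not completable for the universal row $a$.
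\end{thm*}

For these rings $K_0(R)=GW(R)=\Z$, so refining the two invariants to a Grothendieck--Witt class does not help. For $n\geq 4$ we also obtain counter-examples with constant coefficients, in which the origin is replaced by a smooth complete intersection (Corollary \ref{constant}).

The failure comes from a finer degree, with values in stable cohomotopy. One might expect its values to be severely restricted, because a general perturbation of $f$ breaks the multiple zero into simple ones, so that families with a single zero are very special. Our main result says that there is no restriction (Theorem \ref{main} and Corollary \ref{split}). Let $\E_{n,\ell}$ be the space of polynomial maps $\C^n\to\C^n$ which vanish only at the origin and have length $\ell$.

\begin{thm*}
Let $K$ be a finite connected CW complex and let $\alpha$ be a reduced class in the stable cohomotopy group $\pi^0_s(K)$. If $n\geq 3$ and $\dim K\leq 2n-3$, then for every large enough $\ell$ there is a family $K\to\E_{n,\ell}$ of degree $\ell+\alpha$. Moreover, for $1\leq j\leq 2n-4$, for $\ell$ large enough and for a suitable base point, the degree
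$$\pi_j(\E_{n,\ell})\to\pi_j^s$$
is a split surjection onto the $j$-th stable homotopy group of spheres.
\end{thm*}

For a single map over a field, the local degree is the quadratic form of Eisenbud--Levine and Khimshiashvili (\cite{EL}, \cite{KW}), and the question of which forms occur is studied in \cite{QSW}. The closest results for families are those of Segal \cite{Se2}, Mostovoy \cite{Mo} and Aumonier \cite{Au}, which compare holomorphic and continuous maps to projective spaces. In our setting they concern homogeneous $f$, whereas the maps we construct are not homogeneous.

Here is the strategy. Start with $r=n-1$ polynomials in $r$ variables having no common zero at infinity, and split their finite zero scheme into disjoint pieces $Y_i$. The homogenized polynomials define the cone over this scheme, a curve in $\C^n$. As last equation we take a function which equals $t^{a_i}$ on the cone over $Y_i$, where $t$ is the homogenizing variable. The origin is then the only zero, and the degree is $\sum a_i[Y_i]$. The total class $\sum[Y_i]$ is constant, but the individual classes are not, and unequal exponents make them visible. It remains to show that a piece can carry any class. For this we use Segal's theorem on configuration spaces \cite{Se1}, and observe that allowing two points of a piece to merge has the effect of the plus construction. The idea of representing cohomotopy classes by components of complete intersections comes from Voevodsky's framed correspondences (see \cite{EHKSY}). The use of Steenrod operations to obstruct completions goes back to Raynaud \cite{Ra}.

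These results leave two problems open. We do not obtain a sufficient condition for completability over a ring to replace Nori's. We also do not determine the homotopy type of $\E_{n,\ell}$ for large $\ell$ (see Question \ref{open}).

\subsection*{Conventions}
Rings are commutative. The letter $K$ denotes a finite connected CW complex, and homotopy classes of maps from $K$ are free. We identify $S^{2n-1}$ with the unit sphere of $\C^n$ and $S^{2n}$ with the one-point compactification of $\C^n$.


\section{Unimodular rows}\label{um}

\subsection{Endomorphisms of the punctured affine space}

For a ring $R$, let $\End_n(R)$ be the set of rows $f=(f_1,\ldots,f_n)$ over $R[x_1,\ldots,x_n]$ such that the ideals $(f_1,\ldots,f_n)$ and $(x_1,\ldots,x_n)$ have the same radical. Such a row defines an endomorphism of $\A^n_R-0$.

The \emph{length} of $f\in\End_n(\C)$ is $\dim\C[x_1,\ldots,x_n]/(f_1,\ldots,f_n)$. It is equal to the Brouwer degree of $f/|f|:S^{2n-1}\to S^{2n-1}$, and is therefore constant in connected families. In particular, an element of $\End_n(R)$ has a well-defined length when $R$ is a finitely generated domain over $\C$. We let $\E_{n,\ell}\subset\End_n(\C)$ be the set of rows of length $\ell$. It is topologized as the direct limit of its subsets of bounded degree, each carrying the Euclidean topology on the coefficients. A \emph{family} is a continuous map $K\to\E_{n,\ell}$.

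Let $R$ be a $\C$-algebra. We say that $f\in\End_n(R)$ is \emph{completable} if its image in $R\otimes A_n$ is a completable row. Equivalently, $f(a)$ is completable for each unimodular row $a$ over each $R$-algebra. We say that a family $s\mapsto f_s$ over $K$ is \emph{topologically completable} if the map
$$K\times S^{2n-1}\to\C^n-0,\qquad (s,x)\mapsto f_s(x)$$
lifts continuously along the first column map $\pr:SL_n(\C)\to\C^n-0$. If $R$ is finitely generated and $f$ is completable, then the family induced by any continuous map $K\to\spec R(\C)$ is topologically completable. To see this, set $y=\overline x$ in a completion and transpose.

\subsection{Monic systems}\label{monic}

Let $r\geq 1$ and $d\geq 2$. A \emph{monic system} of degree $d$ over $R$ is a row $\varphi=(\varphi_1,\ldots,\varphi_r)$ over $R[w_1,\ldots,w_r]$ such that $\varphi_i-w_i^d$ has total degree less than $d$ for each $i$. The algebra $B_\varphi=R[w]/(\varphi)$ is free over $R$ on the monomials whose exponents are all less than $d$. We always represent elements of $B_\varphi$ in this basis, hence by polynomials of degree at most $r(d-1)$.

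A \emph{simple zero} of $\varphi$ is a point $c\in R^r$ such that $\varphi(c)=0$ and the Jacobian matrix $D\varphi(c)$ is invertible. Using divided differences, write $\varphi(w)=\Delta(w,c)(w-c)$ for a matrix $\Delta$ of polynomials, and set
$$\varepsilon_c=\det\Delta(w,c)/\det D\varphi(c)\in B_\varphi.$$
Cramer's rule gives $(w_i-c_i)\varepsilon_c=0$, so $g\varepsilon_c=g(c)\varepsilon_c$ for all $g\in B_\varphi$. As $\varepsilon_c(c)=1$, we see that $\varepsilon_c$ is an idempotent with $\varepsilon_cB_\varphi\simeq R$. Over $\C$, the formula shows that it depends continuously on $(\varphi,c)$.

Let now $e_1,\ldots,e_k\in B_\varphi$ be orthogonal idempotents with sum $1$, and let $a_1,\ldots,a_k\geq r(d-1)$ be integers. In the variables $z=(z_1,\ldots,z_r)$ and $t$, define
\begin{equation}\label{cone}
f(z,t)=\Big(t^d\varphi_1(z/t),\ \ldots,\ t^d\varphi_r(z/t),\ \sum_{i=1}^k t^{a_i}e_i(z/t)\Big).
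\end{equation}

\begin{lem}\label{endo}
The row $f$ belongs to $\End_{r+1}(R)$.
\end{lem}

\begin{proof}
By the bounds on the degrees, the entries of $f$ are polynomials without constant term. Let $\mathfrak p$ be a prime ideal containing them. If $t\notin\mathfrak p$, then $z/t$ is a zero of $\varphi$ over the residue field of $\mathfrak p$. One of the $e_i$ takes the value $1$ there and the others vanish. The last entry of $f$ is then $t^{a_i}\neq 0$, which is absurd. So $t\in\mathfrak p$. The first $r$ entries are congruent to $z_1^d,\ldots,z_r^d$ modulo $t$, and therefore $\mathfrak p$ contains the $z_i$ as well.
\end{proof}


\section{Cohomotopy groups}\label{coh}

\subsection{The basics}

For $r\geq 1$, consider the abelian group
$$Q_r(K)=[K,\Omega^{2r}S^{2r}].$$
It is the direct sum of $\Z$, the classes of constant maps, and of the group $[K,\Omega_0^{2r}S^{2r}]$ of \emph{reduced} classes. The colimit of these groups under the double suspension $\Sigma^2:Q_r(K)\to Q_{r+1}(K)$ is the ring $\pi^0_s(K)$, whose product is induced by composition. By Freudenthal's theorem, $Q_r(K)\to\pi_s^0(K)$ is onto if $\dim K\leq 2r-1$. For $j\geq 1$ we have $\pi^0_s(S^j)=\Z\oplus\pi_j^s$, and $\pi^s_j$ is an ideal of square zero.

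\subsection{The index}

Let $U\subset K\times\C^r$ be open and let $h:U\to\C^r$ be a continuous map with compact zero set. Choose an open neighbourhood $V$ of the zero set with compact closure in $U$, and $\epsilon>0$ with $|h|\geq\epsilon$ on the boundary of $V$. The map
$$K\times S^{2r}\to\C^r/\{|v|\geq\epsilon\}\simeq S^{2r}$$
which is $h$ on $V$ and the base point elsewhere defines the \emph{index} $\ind(h)\in Q_r(K)$. This is the Pontryagin--Thom construction (compare \cite{Do}). If $Y$ is open and closed in the zero set, we write $\ind(h,Y)$ for the index of the restriction of $h$ to a neighbourhood of $Y$ containing no other zero. We use the following properties.
\begin{enumerate}[(1)]
\item The index is natural in $K$, and depends only on the germ of $h$ along its zero set.
\item It is invariant under homotopies whose total zero set is compact.
\item For $\tau\in\C$, the index of $(s,w,t)\mapsto(h(s,w),t-\tau)$ is $\Sigma^2\ind(h)$.
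\item If the last coordinate of $\C^r$ takes finitely many values on the zero set, then $\ind(h)$ is the sum of the indices along the corresponding level sets.
\end{enumerate}
The first three are immediate. In the situation of (4), the map defining the index factors through the pinch map attached to small disjoint discs around these values, and this pinch map defines the addition. Additivity over an arbitrary decomposition of the zero set may fail before suspension, and we do not use it.

\begin{defin}
The \emph{cohomotopy degree} of a family $f:K\to\E_{n,\ell}$ is the index $\Deg(f)\in Q_n(K)$ of $(s,x)\mapsto f_s(x)$. We write $\Deg^s(f)$ for its image in $\pi_s^0(K)$.
\end{defin}

Deforming $f_s$ radially to the cone on $f_s/|f_s|:S^{2n-1}\to S^{2n-1}$, we see that $\Deg(f)$ is represented by the unreduced suspensions of these maps. So $\Deg$ is induced by a continuous map $\E_{n,\ell}\to\Omega_\ell^{2n}S^{2n}$, and its component in $\Z$ is the length. In particular, it gives homomorphisms $\pi_j(\E_{n,\ell})\to\pi_j^s$ for $j\geq 1$.

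\subsection{Some computations}

We apply Section \ref{monic} to the ring of continuous complex functions on $K$. Thus $\varphi$ and the $e_i$ depend continuously on $s\in K$, and \eqref{cone} is a family by Lemma \ref{endo}. The zero set of $\varphi$ in $K\times\C^r$ is the disjoint union of the compact sets $Y_i$ on which $e_i=1$.

\begin{prop}\label{formula}
In $Q_{r+1}(K)$ we have
$$\Deg(f)=\sum_{i=1}^k a_i\,\Sigma^2\ind(\varphi,Y_i)\qquad\text{and}\qquad\sum_{i=1}^k\Sigma^2\ind(\varphi,Y_i)=d^r.$$
\end{prop}

\begin{proof}
We omit the variable $s$, and write $v(w,t)=\sum t^{a_i}e_i(w)$. Subtract $\lambda\in[0,1]$ from the last entry of $f$. The zeros are the points $(tw,t)$ with $w\in Y_i$ and $t^{a_i}=\lambda$, and they form a compact set. Hence $\Deg(f)$ is the index of $(t^d\varphi(z/t),v(z/t,t)-1)$.

Let $D\subset\C$ be the complement of a closed ray from $0$ containing no $a_i$-th root of unity, for any $i$. We may restrict to $t\in D$, where we fix a logarithm. The homotopy
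$$\big(t^{\lambda d}\varphi(t^{-\lambda}z),\ v(t^{-\lambda}z,t)-1\big),\qquad\lambda\in[0,1],$$
has as zeros the points $(t^\lambda w,t)$ with $w\in Y_i$ and $t^{a_i}=1$. So $\Deg(f)$ is the index of $(\varphi(w),v(w,t)-1)$.

Choose disjoint open neighbourhoods $U_i\subset K\times\C^r$ of the $Y_i$, and restrict this map to the union of the $U_i\times\C$. On $U_i\times\C$, the functions $v$ and $t^{a_i}$ agree wherever $\varphi=0$. The linear homotopy between them thus leaves the zero set unchanged. We then deform $t^{a_i}-1$ to $t^{a_i}-\rho_i^{a_i}$, where the $\rho_i$ are distinct positive numbers. The zero set is now the union of the sets $Y_i\times\{\tau\}$ with $\tau^{a_i}=\rho_i^{a_i}$, and these lie on distinct levels of $t$. Near the simple root $\tau$, the last entry can be deformed to $t-\tau$. Properties (3) and (4) give the first formula.

The argument of the last paragraph also applies when all $a_i$ are equal to $1$. It then shows that $\sum\Sigma^2\ind(\varphi,Y_i)$ is the index of $(\varphi(w),t-1)$, which is $\Sigma^2\ind(\varphi)$. Finally, the zeros of $\varphi$ stay bounded when its terms of degree less than $d$ are scaled to $0$. Hence $\ind(\varphi)=\ind(w_1^d,\ldots,w_r^d)=d^r$.
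\end{proof}

\subsection{Configuration spaces}

Let $r\geq 2$, and let $C_m$ be the space of subsets with $m$ elements of the half-space $\{\mathrm{Re}\,w_1>0\}\subset\C^r$. It has the homotopy type of a finite complex, by which we tacitly replace it. Its fundamental group is the symmetric group $\mathfrak S_m$. The map which is $w\mapsto w-c$ near each point $c$ of a configuration has an index $\sigma_m\in Q_r(C_m)$, the scanning map.

The classes $\sigma_m-m$ define a map from the telescope $C_\infty$ of the stabilization maps $C_m\to C_{m+1}$ to $\Omega_0^{2r}S^{2r}$. This map is \emph{acyclic}. The homology equivalence is Segal's theorem \cite{Se1}, and we refer to \cite[Theorem B]{MP} for the acyclic form.

For $m\geq 5$, let $C_m^+$ be the plus construction with respect to the alternating group. We may take it to be a finite complex. As the suspension of $C_m\to C_m^+$ is an equivalence, the restriction $Q_r(C_m^+)\to Q_r(C_m)$ is bijective. Let $\sigma_m^+$ be the class extending $\sigma_m$.

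\begin{lem}\label{segal}
For any reduced $\alpha\in Q_r(K)$, there are $m\geq 5$ and a map $\beta:K\to C_m^+$ such that $\beta^*\sigma_m^+=m+\alpha$.
\end{lem}

\begin{proof}
By acyclicity, $C_\infty^+\to\Omega_0^{2r}S^{2r}$ is a weak equivalence. The alternating group on five letters normally generates the one on $m$ letters, so $C_m^+$ is the homotopy pushout of $C_m\leftarrow C_5\to C_5^+$. Thus $C_\infty^+$ is the telescope of the $C_m^+$. Since $K$ is compact, $\alpha$ factors through a finite stage.
\end{proof}


\section{The symbol $H_p$}\label{symbolic}

Let $p$ be a prime and $q=\max(2,p-1)$. Let $\theta$ be the Steenrod operation $P^1$ if $p$ is odd and $Sq^4$ if $p=2$. In both cases $\theta$ has degree $2q$. Its action on the mod $p$ cohomology of a mapping cone defines the Hopf invariant, a homomorphism
$$H_p:\pi^s_{2q-1}\to\Z/p.$$
For a family $f:S^{2q-1}\to\E_{n,\ell}$ with $\Deg^s(f)=\ell+\alpha$, we set $H_p(f)=H_p(\alpha)$.

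\begin{prop}\label{obstruction}
Suppose that $n\geq 3$ and that $p$ divides both $n-1$ and $\ell$. If $f:S^{2q-1}\to\E_{n,\ell}$ is topologically completable, then $H_p(f)=0$.
\end{prop}

\begin{proof}
Let $G=SL_n(\C)$, let $F:S^{2q-1}\times S^{2n-1}\to G$ be a lift of $f$, and fix $x_0\in S^{2n-1}$. Put $h(s)=F(s,x_0)$ and $F'(s,x)=h(s)^{-1}F(s,x)$. Then $F'$ defines an element of
$$[S^{2q-1},\Omega^{2n-1}G]=\pi_{2n-1}(G)\oplus\pi_{2n+2q-2}(G).$$
Let $\gamma$ be its second component, and $\beta=\pr_*\gamma\in\pi_{2n+2q-2}(S^{2n-1})$. The maps $\pr F'(s,\cdot)$ have stable class $\ell+\beta$. The linear maps $h(s)$ have stable class $1+\alpha'$ for some $\alpha'\in\pi^s_{2q-1}$. Since $f_s=h(s)\circ\pr F'(s,\cdot)$, we get
$$\Deg^s(f)=(1+\alpha')(\ell+\beta)=\ell+\ell\alpha'+\beta.$$
As $p$ divides $\ell$, it suffices to prove that $H_p(\beta)=0$.

Replace $G$ by $SU(n)$, and consider the inclusion
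$$\iota:S^{2n-1}=SU(n)/SU(n-1)\to W=SU/SU(n-1).$$
The class $\iota_*\beta$ comes from $\pi_{2n+2q-2}(SU)$, which is zero by Bott periodicity. So $\iota$ extends to a map $\kappa:C_\beta\to W$ from the mapping cone of $\beta$. The mod $p$ cohomology of $W$ is an exterior algebra on classes $\xi_i$ of degree $2i+1$, for $i\geq n-1$, and
$$P^k\xi_i=\tbinom ik\,\xi_{i+k(p-1)},$$
where $P^k$ means $Sq^{2k}$ if $p=2$ (\cite{BS}). The class $\kappa^*\xi_{n-1}$ generates $H^{2n-1}(C_\beta,\Z/p)$, so we have to check that $\kappa^*\theta\xi_{n-1}=0$.

If $p$ is odd, then $P^1\xi_{n-1}=(n-1)\xi_{n+p-2}=0$. If $p=2$, then $n$ is odd and $\xi_{n+1}=Sq^2\xi_n$. Now $\kappa^*\xi_n=0$, because $C_\beta$ has no cell of dimension $2n+1$. Hence $\kappa^*\xi_{n+1}=0$, and $Sq^4\xi_{n-1}$ is a multiple of $\xi_{n+1}$.
\end{proof}

We next show that the symbol is nontrivial on algebraic families. We embed $S^{2q-1}$ in $\spec{A_q}(\C)$ by $s\mapsto(s,\overline s)$, so that $H_p(f)$ is defined for $f\in\End_n(A_q)$.

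\begin{prop}\label{nontrivial}
Let $r\geq q$, and let $\ell\geq(rp+1)(p+1)^r$ be divisible by $p$. Then there is an $f\in\End_{r+1}(A_q)$ of length $\ell$ with $H_p(f)\neq 0$.
\end{prop}

\begin{proof}
By Suslin's theorem, there is a matrix $g\in SL_q(A_q)$ with first column $(x_1^{(q-1)!},x_2,\ldots,x_q)^t$. Let $V$ be the vector bundle on $S^{2q}$ with clutching function $g|_{S^{2q-1}}$. Its Euler class is, up to sign, the degree of this column, so $c_q(V)=\pm(q-1)!$. The linear maps $g(s)$ have stable class $1+J(g)$, and the mapping cone of $J(g)$ is stably the Thom space of $V$ (\cite[\S 10]{Ad}). If $p=2$, then $Sq^4$ multiplies the Thom class by $c_2(V)=\pm1$. If $p$ is odd, then $P^1$ multiplies it by the sum of the $q$-th powers of the Chern roots. By Newton's formula this is $\pm qc_q(V)=\pm(p-1)!$. In both cases $H_p(J(g))\neq 0$.

View $g$ in $SL_r(A_q)$. Let $d=p+1$, and consider the monic system over $A_q$ given by
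$$\varphi_i=w_i^d+(gw)_i,\qquad 1\leq i\leq r.$$
The origin is a simple zero. Over $S^{2q-1}$, the index of $\varphi$ there is that of its linear part, which is stably $1+J(g)$. Put $b=rp+1$ and $c=\ell-bd^r$. Then $b\geq r(d-1)$, $c\geq 0$ and $c\equiv-1\pmod p$. Let $f$ be the row \eqref{cone} attached to the idempotents $\varepsilon_0$, $1-\varepsilon_0$ and the exponents $b+c$, $b$. Proposition \ref{formula} gives
$$\Deg^s(f)=bd^r+c(1+J(g))=\ell+cJ(g).$$
So $f$ has length $\ell$, and $H_p(f)=-H_p(J(g))\neq 0$.
\end{proof}


\section{The degree map}\label{degree_map}

\subsection{The image of the map}

Fix $r\geq 2$ and $m\geq 5$, and let $d=2m+2$. Let $P$ be the space of pairs $(\varphi,e)$ such that
\begin{enumerate}[(1)]
\item $\varphi$ is a monic system of degree $d$ over $\C$ with $\varphi(0)=0$ and $D\varphi(0)=1$;
\item $e\in B_\varphi$ is an idempotent with $\dim eB_\varphi=m$ and $e(0)=0$.
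\end{enumerate}
It is topologized by the coefficients of $\varphi$ and $e$. Let $Y(\varphi,e)\subset\C^r-0$ be the set of zeros of $\varphi$ at which $e=1$. A map $\gamma:K\to P$ defines a compact set $Y\subset K\times\C^r$, and we write $\ind(\gamma)=\ind(\varphi,Y)\in Q_r(K)$.

\begin{lem}\label{plus}
There is a map $\gamma:C_m^+\to P$ with $\ind(\gamma)=\sigma_m^+$.
\end{lem}

\begin{proof}
Let $P^\circ\subset P$ be the subset where $Y(\varphi,e)$ has $m$ elements. These are then simple zeros of $\varphi$, and $e$ is the sum of the corresponding $\varepsilon_c$. Let $\mathcal F$ be the space of sets of $m$ points in $\C^r-0$, each labelled by an element of $GL_r(\C)$. Labelling $c$ by $D\varphi(c)$ gives a map $P^\circ\to\mathcal F$. Its fibres consist of the monic systems with prescribed $1$-jets at $m+1$ distinct points, one of which is the origin. Polynomials of degree at most $2m+1$ have arbitrary $1$-jets at $m+1$ points. Indeed, one can adjust the jet at one point by using an affine function multiplied by the squares of $m$ affine functions, each vanishing at one of the other points but not at the given one. As $2m+1<d$, the map $P^\circ\to\mathcal F$ is a bundle of affine spaces, and so a homotopy equivalence.

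Labelling all points by the identity matrix gives a map $C_m\to\mathcal F$, which we lift to $\gamma_0:C_m\to P^\circ$. Near each point $c$ of a configuration, $\varphi$ can be deformed to its linear part $w-c$. Therefore $\ind(\gamma_0)=\sigma_m$.

We claim that the image of $\pi_1(P^\circ)$ in $\pi_1(P)$ is abelian. Since $r\geq 2$, the space of sets of $m$ points in $\C^r-0$ has fundamental group $\mathfrak S_m$. The space $\mathcal F$ fibres over it with fibre $GL_r(\C)^m$. So $\pi_1(P^\circ)$ is an extension of $\mathfrak S_m$ by an abelian group $T$. It suffices to find a loop in $P^\circ$ which maps to a transposition and is contractible in $P$. The kernel of $\pi_1(P^\circ)\to\pi_1(P)$, being normal, then maps onto $\mathfrak S_m$, and so the image of $\pi_1(P^\circ)$ equals that of $T$.

For $\lambda$ in a small closed disc around $0$, set
$$\varphi_1=w_1\big((w_1-1)^2-\lambda\big)\Big(w_1^{d-3}+\frac1{1-\lambda}\Big),\qquad\varphi_i=w_i^d+w_i\quad(i\geq 2).$$
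This system satisfies (1). The roots of the last factor of $\varphi_1$ are simple, are continuous functions of $\lambda$ on the disc, and stay away from $0$ and $1$. Choose $m-2$ of them, say $\omega_1(\lambda),\ldots,\omega_{m-2}(\lambda)$. Let $e$ be the idempotent which equals $1$ exactly at the points
$$(1\pm\sqrt\lambda,0,\ldots,0)\qquad\text{and}\qquad(\omega_k(\lambda),0,\ldots,0),\quad 1\leq k\leq m-2.$$
It satisfies (2). It is continuous on the whole disc, since it is obtained by the Chinese remainder theorem from factorizations of the $\varphi_i$ into coprime monic factors which are continuous in $\lambda$. We thus have a disc in $P$. Its boundary lies in $P^\circ$, exchanges the first two points and fixes the others. This proves the claim.

It follows that $\gamma_0:C_m\to P$ kills the commutator subgroup of $\mathfrak S_m$. By the universal property of the plus construction, it extends to a map $\gamma:C_m^+\to P$. The class $\ind(\gamma)$ restricts to $\sigma_m$, hence equals $\sigma_m^+$.
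\end{proof}

\begin{thm}\label{main}
Let $n\geq 3$ and let $\alpha\in Q_{n-1}(K)$ be reduced. For every large enough integer $\ell$, there is a family $f:K\to\E_{n,\ell}$ with
$$\Deg(f)=\ell+\Sigma^2\alpha.$$
In particular, if $\dim K\leq 2n-3$, then any reduced class in $\pi_s^0(K)$ is of the form $\Deg^s(f)-\ell$ for every large enough $\ell$.
\end{thm}

\begin{proof}
Let $r=n-1$. Composing the maps of Lemmas \ref{segal} and \ref{plus}, we find an integer $m$ and a map $K\to P$ of index $m+\alpha$. This is a monic system $\varphi$ of degree $d=2m+2$, together with an idempotent $e$, both depending continuously on a point of $K$. The origin is a simple zero of index $1$, and $e\varepsilon_0=e(0)\varepsilon_0=0$.

Let $b=r(d-1)$ and let $c\geq 0$ be any integer. Let $f$ be the family \eqref{cone} attached to the idempotents
$$e,\qquad\varepsilon_0,\qquad 1-e-\varepsilon_0$$
and the exponents $b+1$, $b+c$, $b$. By Proposition \ref{formula},
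$$\Deg(f)=bd^r+\Sigma^2(m+\alpha)+c=(bd^r+m+c)+\Sigma^2\alpha.$$
So every $\ell\geq bd^r+m$ occurs. The last statement follows from Freudenthal's theorem.
\end{proof}

\begin{cor}\label{split}
Let $1\leq j\leq 2n-4$. For every large enough $\ell$ and a suitable base point, the degree $\pi_j(\E_{n,\ell})\to\pi_j^s$ is a split surjection.
\end{cor}

\begin{proof}
The space $\Omega_0^{2n-2}S^{2n-2}$ is of finite type, so it receives a $(j+1)$-connected map $\alpha$ from a finite complex $K$. Let $f$ be the family given by the theorem. The composite
$$\pi_{j+2n-2}(S^{2n-2})\simeq\pi_j(K)\to\pi_j(\E_{n,\ell})\to\pi_j^s$$
is the stabilization map, which is an isomorphism for $j\leq 2n-4$.
\end{proof}

\subsection{The counter-example}

Let $R$ be a smooth $\C$-algebra, $X=\spec R$ and $f\in\End_n(R)$. The Koszul complex of $f$, with its symmetric form, has a class in the Witt group $W^n_{X\times 0}(X\times\A^n)$, which is isomorphic to $W(R)$ by d\'evissage. This class is the degree $\deg(f)$. The definition is that of \cite[\S 4]{Fa}, with $R$ in place of the ground field. Its value at a closed point is the length modulo $2$, in $W(\C)=\Z/2$.

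\begin{lem}\label{witt}
If $q$ is even, then $K_0(A_q)=\Z$, $W(A_q)=\Z/2$ and $GW(A_q)=\Z$. In particular, $\deg(f)=0$ for any $f\in\End_n(A_q)$ of even length.
\end{lem}

\begin{proof}
The scheme $\spec{A_q}$ is a bundle of affine spaces over $\A^q-0$, so it has the same $K_0$ and the same Witt group. The first statement follows. For the second, localization and d\'evissage (see \cite{Ba}) give an exact sequence
$$W(\C)\to W(\A^q-0)\to W^{1-q}(\C).$$
The last group vanishes because $1-q$ is odd, and any closed point splits the first map. The third statement follows from the exact sequence $K_0\to GW\to W\to 0$.
\end{proof}

\begin{thm}\label{counter}
Let $n\geq 3$, let $p$ be a prime dividing $n-1$ and let $q=\max(2,p-1)$. Let $\ell$ be a multiple of $(n-1)!$ with
$$\ell\geq\big((n-1)p+1\big)(p+1)^{n-1}.$$
Then there is an $f\in\End_n(A_q)$ of length $\ell$, with $\deg(f)=0$, which is not completable.
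\end{thm}

\begin{proof}
We have $q\leq n-1$, and $p$ divides $\ell$. Proposition \ref{nontrivial}, with $r=n-1$, gives an $f$ of length $\ell$ with $H_p(f)\neq 0$. By Proposition \ref{obstruction}, the induced family over $S^{2q-1}$ is not topologically completable. So $f$ is not completable. Both $q$ and $\ell$ are even, and Lemma \ref{witt} shows that $\deg(f)=0$.
\end{proof}

The parameters can be traded for additional variables.

\begin{cor}\label{constant}
Let $n\geq 4$ and $N\geq 1$. There is a row $h=(h_1,\ldots,h_n)$ over a polynomial ring $S$ over $\C$ with the following properties. Its zero set is a smooth irreducible complete intersection of codimension $n$, its multiplicity along this set is divisible by $N$, and it is not completable over $S[v_1,\ldots,v_n]/(\sum h_iv_i-1)$.
\end{cor}

\begin{proof}
Take $p$ and $q$ as in the theorem. As $n\geq 4$, we have $q\leq n-2$. Proposition \ref{nontrivial} gives an $f\in\End_{n-1}(A_q)$ with $H_p(f)\neq 0$ and length $\ell$ divisible by $pN$. Denote its $n-1$ variables by $z$, lift $f$ to a row $\tilde f$ over $S=\C[x,y,z]$, and set
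$$h=\Big(\tilde f,\ \sum x_iy_i-1\Big).$$
The zero set of $h$ is $\spec{A_q}\times 0$, and the multiplicity is $\ell$.

Suppose that $h$ is completable. Substituting $v=\overline h/|h|^2$, we get a continuous lift of $h$ to $SL_n(\C)$ outside its zero set. The family over $S^{2q-1}$ defined by
$$h_s(z,\tau)=h\big(s,(1+\tau)\overline s,z\big)=\big(\tilde f(s,(1+\tau)\overline s,z),\ \tau\big)$$
is then topologically completable. Scaling $\tau$ to $0$ inside $\tilde f$ deforms it within $\E_{n,\ell}$ to $(f_s(z),\tau)$. Its symbol is therefore $H_p(f)\neq 0$, which contradicts Proposition \ref{obstruction}.
\end{proof}

Theorem \ref{main} produces only suspensions, and says nothing about the kernel of the degree. The theorems of Segal and Mostovoy on homogeneous maps suggest the following.

\begin{quest}\label{open}
Let $n\geq 2$. Does the connectivity of the map from $\E_{n,\ell}$ to the space of self-maps of $S^{2n-1}$ of degree $\ell$ tend to infinity with $\ell$?
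\end{quest}


\end{document}
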